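\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Span}{span}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OK}{\mathcal{O}_K}

\numberwithin{equation}{section}

\begin{document}
\title{Odd Zeta Values in Arithmetic Progressions and a multivariate Determinant Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\paragraph{Abstract}
By the theorem of Ball and Rivoal, \(\zeta(k)\) is irrational for infinitely many odd integers \(k\). We prove that the same holds in every arithmetic progression of odd integers. In particular, infinitely many of the numbers \(\zeta(4m+1)\) and infinitely many of the numbers \(\zeta(4m+3)\) are irrational. More precisely, the values with \(k\leq s\) in a given progression span a space over \(\Q\) whose dimension is at least a positive power of \(s\) for all large \(s\), and at least a power with exponent greater than \(1/2\) for infinitely many \(s\). The proofs use a sum of digamma functions in several variables, which is differentiated at the points of a lattice in an irrational direction. The method also applies to Dirichlet \(L\)-functions and to Hurwitz zeta functions.

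\section{Introduction}

Apéry's proof of the irrationality of \(\zeta(3)\) (see \cite{Apery}) rests on rational approximations built from the values at \(z=1\) of the polynomials
\[\sum_{k=0}^n \binom{n}{k}^2\binom{n+k}{k}^2 z^k .\]
These polynomials solve a Hermite-Padé problem, and their asymptotic behavior in the complex plane was determined by Neuschel (see \cite{Neuschel}). The question behind the study of such approximations is to decide for which odd integers \(k\geq 3\) the number \(\zeta(k)\) is irrational. It is expected that all of these numbers, together with \(1\), are linearly independent over \(\Q\). The only further individual case that has been settled is \(k=5\), in a recent preprint of Fauzan (see \cite{Fauzan}).

More is known about the sequence as a whole. Ball and Rivoal (see \cite{BR}, \cite{Rivoal}) proved that the dimension of the space spanned by \(1,\zeta(3),\zeta(5),\ldots,\zeta(s)\) grows at least like a multiple of \(\log s\). Fischler (see \cite{FischlerSiegel}) improved this to
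\begin{equation}\label{Fis}
\dim_{\Q}\Span_{\Q}\{1,\zeta(3),\zeta(5),\ldots,\zeta(s)\}\geq 0.21\sqrt{\frac{s}{\log s}}
\end{equation}
for large odd \(s\). The number of irrational terms has been estimated by Fischler, Sprang and Zudilin (see \cite{FSZ}), by Lai and Yu (see \cite{LaiYu}), and most recently by Fischler, Lai, Sprang and Zudilin (see \cite{FLSZ}), whose lower bound is \(2.78\sqrt{s\log\log s/\log s}\). Analogues for Dirichlet series with periodic coefficients are due to Nishimoto, Fischler and Mistiaen (see \cite{Nishimoto}, \cite{FischlerL}, \cite{Mistiaen}). Irrational values have also been located in long blocks of consecutive odd integers by Zudilin (see \cite{Zudilin}), and far apart from each other by Fischler (see \cite{FischlerDist}).

In all of these results, the only congruence condition that can be imposed on \(k\) is its parity. Even and odd values are separated by a reflection of the summation variable, the well-poised symmetry of Ball and Rivoal. To separate the classes modulo \(4\) in the same way one would need a rotation by a right angle, and such a rotation does not preserve the integers. Counting does not help either, since a residue class contains a positive proportion of the integers up to \(s\). To our knowledge, it has not been excluded so far that all of the numbers
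\[\zeta(7),\ \zeta(11),\ \zeta(15),\ \zeta(19),\ \ldots\]
are rational, and the same is true for \(\zeta(9),\zeta(13),\zeta(17),\ldots\).

In this paper we treat all arithmetic progressions. Let \(q\geq2\) be even, let \(a\) be odd, let \(r=\varphi(q)\), where \(\varphi\) is Euler's function, and put
\[\delta_{a,q}(s)=\dim_{\Q}\Span_{\Q}\big(\{1\}\cup\{\zeta(k): 2\leq k\leq s,\ k\equiv a \bmod q\}\big).\]
In Theorem \ref{MAIN1} we show that there is a constant \(c>0\) such that
\begin{equation}\label{I1}
\delta_{a,q}(s)\geq c\,\frac{s^{1/(2r)}}{\sqrt{\log s}}\qquad\text{for all large } s.
\end{equation}
Hence every arithmetic progression of odd integers contains infinitely many \(k\) for which \(\zeta(k)\) is irrational. For \(q=2\) we regain (\ref{Fis}) up to the constant. The exponent in (\ref{I1}) becomes small for large moduli, but in Theorem \ref{MAIN2} we show that
\begin{equation}\label{I2}
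\delta_{a,q}(s)\geq c\left(\frac{s}{\log^3 s}\right)^{\frac{r+1}{2r+1}}\qquad\text{for infinitely many } s.
\end{equation}
This exponent is greater than \(1/2\) for every modulus. Thus, for infinitely many \(s\), a single progression supplies more linearly independent values than (\ref{Fis}) guarantees for all odd integers together. For the numbers \(\zeta(4m+1)\), and for the numbers \(\zeta(4m+3)\), the two exponents are \(1/4\) and \(3/5\). We have not been able to prove (\ref{I2}) for all large \(s\). Both theorems are proved for Dirichlet series with periodic coefficients and over an arbitrary number field. The consequences for \(\zeta\) and for Dirichlet \(L\)-functions are stated in Theorem \ref{MAIN3}.

The idea is to replace \(\Z\) by a lattice of rank \(r\) on which the missing rotation does act. Let us describe it for \(q=4\). The function
\[\psi(u)=\sum_{t=1}^{\infty}\left(\frac1{t-u}-\frac1t\right)=\sum_{k=2}^{\infty}\zeta(k)u^{k-1}\]
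changes by a rational function if \(u\) is shifted by an integer. We consider
\[\Psi(x_1,x_2)=\psi(x_1-n)+\psi(-x_1-n)\pm\big(\psi(x_2-n)+\psi(-x_2-n)\big)\]
at points of \(\Z^2\) in a square whose side is proportional to \(n\), and we differentiate only in the direction \((1,\sqrt{-1})\). With the upper sign these derivatives involve no zeta values other than \(\zeta(4m+1)\), and with the lower sign none other than \(\zeta(4m+3)\). From the derivatives of polynomial multiples of \(\Psi\) we form a large matrix. As \(\Psi\) is a sum of analytic functions of one variable each, this matrix is very close to a matrix of small rank. If the zeta values involved span a space of small dimension, they admit good simultaneous approximations, and after substituting these the matrix must actually have small rank. This is excluded by two zero estimates.

Several ingredients come from earlier work. The use of many derivatives, with denominators of size \(s^{O(n)}\) instead of \(e^{O(sn)}\), is taken from Fischler \cite{FischlerSiegel}, and the bound for the common denominator in Lemma \ref{ARITH} is essentially his. Our estimate of minors follows the principle of Laurent's interpolation determinants (see \cite{Laurent}); determinants of growing size are also the basis of \cite{Fauzan} and \cite{FLSZ}. Differentiation along an irrational direction is familiar from the methods of Gelfond and Baker, and we use Philippon's zero estimate (see \cite{Philippon}). The dilations needed for (\ref{I2}) are related to the elimination technique of \cite{FSZ}. What we believe to be new is the multivariate construction which isolates a residue class, together with the rank estimates that make it usable.

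Section 2 contains the arithmetic criterion (Theorem \ref{CRIT}), which does not refer to zeta values. In Section 3 we construct the matrices, verify the assumptions of the criterion (Lemmas \ref{ARITH} and \ref{ANAL}) and prove the lower bounds for the rank (Lemmas \ref{ZERO} and \ref{TRI}). The main results are stated and proved in Section 4.

Throughout the paper, \(\|\cdot\|\) denotes the maximum norm, and number fields are subfields of \(\C\).

\section{A determinant method for matrices of linear forms}

In this section \(K\) is a number field of degree \(D\) which contains \(\sqrt{-1}\), and \(\OK\) is its ring of integers. We fix a vector \(\xi=(\xi_0,\ldots,\xi_{s-1})\in\C^s\) with \(\xi_0=1\). Let \(X\subset\C^s\) be the space of all vectors which satisfy every \(K\)-linear relation satisfied by \(\xi\). It is defined over \(K\), it contains \(\xi\), and its dimension is
\[N=\dim_K\Span_K\{\xi_0,\ldots,\xi_{s-1}\}.\]

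We consider matrices \(M(y)\) whose entries are linear forms in \(y=(y_0,\ldots,y_{s-1})\) with coefficients in \(\OK\). For a subspace \(Y\subset \C^s\) we write \(\rk_Y M\) for the codimension of \(\bigcap_{y\in Y}\ker M(y)\). This is the rank of the matrix obtained by writing the matrices \(M(y)\) one below the other, where \(y\) runs through a basis of \(Y\). For \(H\geq 2\) and \(Q,R\geq 0\), we say that \(M\) is of \emph{type} \((H,Q,R)\) if the following conditions hold.
\begin{itemize}
\item[(a)] There are at most \(e^H\) columns. For each entry and each embedding \(\sigma:K\to\C\), the moduli of the images of the coefficients under \(\sigma\) have sum at most \(e^H\).
\item[(b)] We have \(M(\xi)=M'+M''\), where \(M'\) is a complex matrix of rank at most \(R\) and the entries of \(M''\) have modulus at most \(e^{H-Q}\).
\end{itemize}

\begin{theorem}\label{CRIT}
For every sufficiently large \(Q\) there are a basis \(y^{(1)},\ldots,y^{(N)}\) of \(X\) with \(y^{(1)}_0\neq0\) and real numbers \(g_1\geq\ldots\geq g_N\) with
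\begin{equation}\label{SUM}
g_1+\ldots+g_N\geq \frac{Q}{D},
\end{equation}
which have the following property. If \(M\) is of type \((H,Q,R)\) and if \(g_l\geq 6H\), then the space \(Y_l\) spanned by \(y^{(1)},\ldots,y^{(l)}\) satisfies
\begin{equation}\label{RANK}
\rk_{Y_l}M\leq\frac{2QR}{g_l}.
\end{equation}
\end{theorem}

\begin{remark}
Since \(g_1\geq Q/(DN)\), the case \(l=1\) shows that \(M(y^{(1)})\) has rank at most \(2DNR\) whenever \(Q\geq 6DNH\). Thus a lower bound for the rank of \(M(y)\), valid for all \(y\) with \(y_0\neq 0\), gives a lower bound for \(N\). No entry of \(M(\xi)\) has to be small.
\end{remark}

\begin{remark}
The basis and the numbers \(g_l\) depend only on \(K\), \(\xi\) and \(Q\). We may therefore choose the matrix after they are known. This will be used in the proof of Theorem \ref{MAIN2}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{CRIT}]
Let \(\sigma_1=\mathrm{id},\sigma_2,\ldots,\sigma_{D/2}\) represent the pairs of complex conjugate embeddings of \(K\), and let \(X_\nu\) be the complex span of \(\sigma_\nu(X\cap K^s)\). Under \(y\mapsto(\sigma_\nu y)_\nu\), the group \(X\cap\OK^s\) becomes a lattice in \(\prod_\nu X_\nu\), a real space of dimension \(DN\). Put \(\hat\xi=\xi/\|\xi\|\), and consider the symmetric convex body of all \((u_\nu)_\nu\) with
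\[u_1=c\,\hat\xi+v,\quad |c|\leq e^Q,\quad v\in X,\quad \|v\|\leq1,\qquad \|u_\nu\|\leq 1\quad(\nu\geq2).\]
Its volume is at least \(e^{2Q}\) times a positive number independent of \(Q\). By Minkowski's second theorem, its successive minima \(\mu_1\leq\ldots\leq\mu_{DN}\) have product at most \(e^{-Q}\) for large \(Q\). Hence the numbers \(g_l=-\log\mu_{D(l-1)+1}\) satisfy (\ref{SUM}). Any \(D(l-1)+1\) vectors which are independent over \(\Q\) span a space of dimension at least \(l\) over \(K\). So we can choose, one after the other, \(K\)-linearly independent vectors \(y^{(1)},\ldots,y^{(N)}\in X\cap\OK^s\) with
\[y^{(l)}=c_l\hat\xi+v_l,\qquad |c_l|\leq e^{Q-g_l},\qquad\|v_l\|\leq e^{-g_l},\qquad\|\sigma_\nu y^{(l)}\|\leq e^{-g_l}\quad(\nu\geq2).\]
Suppose that \(y^{(1)}_0=0\). Then \(|c_1|\leq\|\xi\|e^{-g_1}\). As \(g_1\geq Q/(DN)\), all conjugates of all coordinates of \(y^{(1)}\) would have modulus less than \(1\) for large \(Q\). This is impossible for a nonzero vector of algebraic integers.

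Now let \(M\) be of type \((H,Q,R)\) and let \(g=g_l\geq6H\). Dividing (b) by \(\|\xi\|\geq1\), we obtain a decomposition \(M(\hat\xi)=\hat M'+\hat M''\) with the same properties, and the entries of \(\hat M'\) have modulus at most \(2e^H\). For \(\kappa\leq l\) we write
\[M(y^{(\kappa)})=c_\kappa\hat M'+\big(c_\kappa\hat M''+M(v_\kappa)\big).\]
If these \(l\) matrices are written one below the other, the first summands form a matrix of rank at most \(R\) with entries bounded by \(2e^{Q+H-g}\). The second summands have entries bounded by \(2e^{H-g}\).

Let \(\Delta\in\OK\) be a nonzero minor of size \(m\) of the whole matrix, so that \(m\leq e^H\). We expand \(\Delta\) by linearity in the columns into \(2^m\) determinants. Those which take more than \(R\) columns from the first summand vanish. Therefore
\[|\Delta|\leq 2^m\,m!\,e^{QR}\,(2e^{H-g})^m\leq e^{QR}\,(4e^{2H-g})^m\leq e^{QR-mg/2}.\]
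For \(\nu\geq2\) we have \(|\sigma_\nu\Delta|\leq m!\,e^{m(H-g)}\leq1\). Since the norm of \(\Delta\) is at least \(1\), we conclude that \(m\leq 2QR/g\), which is (\ref{RANK}).
\end{proof}

\section{Auxiliary results}

We begin with the construction of the matrices. Let \(q\geq2\) be even, let \(a\) be an integer, and let \(f:\Z\to\overline{\Q}\) be periodic with period \(T\). We write \(L(k,f)=\sum_{t\geq1}f(t)t^{-k}\) and assume that
\begin{equation}\label{PAR}
f(t)\neq(-1)^af(-t)\qquad\text{for some } t\in\Z.
\end{equation}
The reader interested only in \(\zeta\) may take \(f=1\), \(T=1\) and \(a\) odd. Put \(r=\varphi(q)\) and \(\omega=\exp(2\pi\sqrt{-1}/q)\). In this section \(K\) is a number field containing \(\omega\) and \(\sqrt{-1}\), and we suppose that the values of \(f\) lie in \(\OK\). The positive constants \(c_1,c_2,C_1,C_2,\ldots\), and those implied by \(O\) and \(\ll\) in estimates, depend only on \(q\), \(f\) and \(K\).

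The coordinates of \(\lambda=(1,\omega,\ldots,\omega^{r-1})\) form a basis of \(\Z[\omega]\). Hence for \(0\leq\nu<q\) there is a unique linear form \(\ell_\nu\) in \(x=(x_1,\ldots,x_r)\) with integer coefficients such that
\[\ell_\nu(\lambda)=\omega^\nu .\]
We have \(\ell_{\nu}=x_{\nu+1}\) for \(\nu<r\) and \(\ell_{q/2}=-x_1\). Apart from \(\ell_0\) and \(\ell_{q/2}\), none of the forms is a multiple of \(x_1\). By \(\partial\) we denote the derivative in the direction \(\lambda\), so that \(\partial F(x)=\frac{d}{dz}F(x+z\lambda)|_{z=0}\).

The meromorphic function
\[\psi(u)=\sum_{t=1}^\infty f(t)\left(\frac1{t-u}-\frac1t\right)\]
has the Maclaurin series \(\sum_{k\geq1}L(k+1,f)u^k\). For every positive multiple \(m\) of \(T\) it satisfies
\begin{equation}\label{SHIFT}
\psi(u-m)=\psi(u)-\sum_{t=1}^m\frac{f(t)}{t-u}.
\end{equation}
Averaging over the roots of unity gives
\begin{equation}\label{XI}
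\sum_{\nu=0}^{q-1}\omega^{\nu(1-a)}\psi(\omega^\nu z)=\sum_{k=1}^\infty\xi_kz^k,\qquad
\xi_k=\begin{cases}q\,L(k+1,f)&\text{if } k+1\equiv a\bmod q,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
We put \(\xi_0=1\) and \(\xi=(\xi_0,\ldots,\xi_{s-1})\).

The construction depends on three integers \(s\), \(B\) and \(n\). We always assume that \(s\) is larger than a suitable constant, that \(1\leq B\leq s\), and that \(n\) is a multiple of \(T\) which is sufficiently large in terms of \(s\). We abbreviate
\[h=\lfloor s/2\rfloor,\qquad d=2Bn+1,\qquad d^*=(q+r)d.\]
Fix \(\gamma>0\) such that \(|\ell_\nu(x)|\leq\|x\|/(6\gamma)\) for all \(\nu\) and \(x\), and let
\[J=\{j\in T\Z^r:\|j\|\leq\gamma n\},\qquad J'=\{j\in T\Z^r:\|j\|\leq\gamma n/2\}.\]
Then
\begin{equation}\label{THIRD}
|\ell_\nu(j+z\lambda)|\leq n/3\qquad\text{for } j\in J,\ |z|\leq1 .
\end{equation}
For \(1\leq b\leq B\) we define
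\[\Psi_b(x)=\sum_{\nu=0}^{q-1}\omega^{\nu(1-a)}\psi\big(b\ell_\nu(x)-bn\big),\qquad
W_b(x)=\prod_{\nu=0}^{q-1}\binom{b\ell_\nu(x)+bn}{2bn+1}.\]
For \(j\in J\) and \(y\in\C^s\) we define the rational function
\begin{equation}\label{LOC}
\Psi_{b,j}(y;z)=\sum_{k=1}^{s-1}y_k(bz)^k-y_0\sum_{\nu=0}^{q-1}\omega^{\nu(1-a)}\sum_{b\ell_\nu(j)<t\leq bn}\frac{f(t)}{t-b\ell_\nu(j+z\lambda)},
\end{equation}
which is regular at \(z=0\). By (\ref{SHIFT}) and (\ref{XI}) we have
\begin{equation}\label{TRUE}
\Psi_b(j+z\lambda)\equiv\Psi_{b,j}(\xi;z)\pmod{z^s}.
\end{equation}

Let \(\mathcal P\) be the space of polynomials in \(x\) of degree less than \(Bn\) in each variable. It has the basis \(P_\beta(x)=\binom{x_1}{\beta_1}\cdots\binom{x_r}{\beta_r}\), where \(0\leq\beta_1,\ldots,\beta_r<Bn\). Put
\[\Delta=\prod_{p^m\leq d}p^{\min(s,\lfloor d/p^m\rfloor)},\]
where the product runs over all prime powers \(p^m\leq d\). Our matrix \(M(y)\) has rows indexed by the pairs \((j,i)\) with \(j\in J\), \(0\leq i<h\), and columns indexed by the triples \((b,k,\beta)\) with \(1\leq b\leq B\), \(0\leq k<h\). Its entries are
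\begin{equation}\label{MAT}
\Delta^{q+r+1}\left(\frac{d}{dz}\right)^{i+k}\Big[(W_bP_\beta)(j+z\lambda)\,\Psi_{b,j}(y;z)\Big]_{z=0}.
\end{equation}
We identify the vectors on which \(M(y)\) acts with families \((P_{b,k})\) of polynomials in \(\mathcal P\). For Theorem \ref{MAIN1} only the case \(B=1\) is needed.

Our first two lemmas show that Theorem \ref{CRIT} applies to this matrix. The purpose of the factor \(W_b\) is to cancel the poles in (\ref{LOC}), which keeps the denominators small.

\begin{lemma}\label{ARITH}
The entries of \(M(y)\) are linear forms in \(y\) with coefficients in \(\OK\), and condition (a) holds with some \(H\ll Bn\log s\).
\end{lemma}
\begin{proof}
By the estimates of Chebyshev and Mertens,
\[\log\Delta\leq s\sum_{p^m\leq d/s}\log p+d\sum_{d/s<p^m\leq d}\frac{\log p}{p^m}\ll d\log s .\]
For \(1\leq u\leq d\), the coefficient of \(z^k\) in \(\binom zu=\pm\frac zu\prod_{t<u}(1-\frac zt)\) is a sum of terms \(\pm1/(t_1\cdots t_k)\) with distinct integers \(t_1,\ldots,t_k\) in \([1,d]\). If \(k<s\), at most \(\min(s,\lfloor d/p^m\rfloor)\) of these integers are divisible by \(p^m\), so their product divides \(\Delta\). Now let \(G\) be an integer-valued polynomial of degree at most \(d\). Each of its integer translates is an integral combination of \(\binom z0,\ldots,\binom zd\). Hence the Taylor coefficients of \(\Delta G\) of order less than \(s\) at any integer are integers.

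The polynomial \((W_bP_\beta)(j+z\lambda)\) is a product of \(q+r\) factors \(G(u+\eta z)\), with \(G\) as above, \(u\in\Z\) and \(\eta\in\OK\). This proves that the coefficients of \(y_1,\ldots,y_{s-1}\) in (\ref{MAT}) lie in \(\OK\). In each term of the coefficient of \(y_0\), one of the factors is divided by one of its linear divisors. For \(|t|\leq bn\) we have
\[\frac1{u-t}\binom{u+bn}{2bn+1}=\binom{u+bn}{bn+t}\binom{u-t-1}{bn-t}\int_0^1v^{bn+t}(1-v)^{bn-t}\,dv .\]
The integral lies in \((0,1]\) and is an integral combination of \(1,\frac12,\ldots,\frac1d\), so its denominator divides \(\Delta\). The product of the two binomial coefficients is integer-valued and of degree less than \(d\). Hence the coefficient of \(y_0\) lies in \(\OK\), too.

For \(|z|\leq1\), all binomial coefficients that occur have an upper entry of modulus at most \(3Bn\) and a lower entry at most \(d\). They are therefore bounded by \(2^{3Bn+d}\). This remains true if \(\omega\) is replaced by a conjugate. By Cauchy's inequality, the sums in (a) are at most \(\Delta^{q+r+1}\,s!\,sB^s\,e^{O(Bn)}\). The number of columns is \(Bh(Bn)^r\). Since \(n\) is large in terms of \(s\), the lemma follows.
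\end{proof}

\begin{lemma}\label{ANAL}
There is a constant \(C_1\geq1\) such that, for every integer \(Q\geq Bn\), the matrix \(M\) is of type
\[\big(C_1Bn\log s,\ Q,\ C_1Q(Bn)^{r-1}\big).\]
\end{lemma}
\begin{proof}
It remains to verify (b). Since \(i+k<s\), it follows from (\ref{TRUE}) that the entries of \(M(\xi)\) are the numbers \(\Delta^{q+r+1}\partial^{i+k}(W_bP_\beta\Psi_b)(j)\).

For \(\Re u\leq0\) we have \(|\psi(u)|\leq\zeta(2)\,|u|\max|f|\). Thus \(u\mapsto\psi(bu-bn)\) is holomorphic and \(O(Bn)\) on the disk \(|u|\leq n\). On the disk \(|u|\leq n/3\) it differs by \(O(Bn\,e^{-Q})\) from its Taylor polynomial \(p_b\) of degree less than \(Q\). Let \(M'\) be the matrix obtained from \(M(\xi)\) by replacing \(\Psi_b\) with \(\sum_\nu\omega^{\nu(1-a)}p_b(\ell_\nu(x))\). By (\ref{THIRD}), Cauchy's inequality and the bounds in the preceding proof, the entries of \(M(\xi)-M'\) have modulus at most \(e^{O(Bn\log s)-Q}\).

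For each \(\nu\), choose linear coordinates on \(\C^r\) of which \(\ell_\nu\) is the first. Let \(\mathcal V_\nu\) be the space of polynomials of degree less than \(d^*+Q\) in the first coordinate and at most \(d^*\) in each of the others. It is stable under \(\partial\), and it contains all products \(W_bP_\beta\,p_b(\ell_\nu)\), because \(\deg(W_bP_\beta)\leq d^*\). So every column of \(M'\) lies in the image of \(\sum_\nu\mathcal V_\nu\) under the linear map \(F\mapsto(\partial^iF(j))_{j,i}\). Hence
\[\rk M'\leq q\,(d^*+Q)(d^*+1)^{r-1}\ll Q(Bn)^{r-1}.\qedhere\]
\end{proof}

We turn to lower bounds for the rank. They rely on the following statement about polynomials, which is the place where the irrationality of the direction \(\lambda\) is needed.

\begin{lemma}\label{POLY}
There is a constant \(c_1>0\) with the following property. Let \(t\geq1\) be an integer and let \(n\) be sufficiently large in terms of \(t\). If \(P\in\C[x]\) is not zero and \(P(j+z\lambda)\equiv0\pmod{z^t}\) for all \(j\in J'\), then
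\[\deg P\geq c_1t^{1/r}n.\]
\end{lemma}
\begin{proof}
We use Philippon's zero estimate (\cite[Théorème 2.1]{Philippon}, see also \cite[Chapter 8]{Waldschmidt}). For the additive group \(\C^r\) and one direction of differentiation it reads as follows. Let \(\Sigma\subset\C^r\) be a finite set containing \(0\), and let \(S\geq0\) be an integer. Suppose that \(P\neq0\) and that \(\partial^iP\) vanishes on the \(r\)-fold sum \(\Sigma+\ldots+\Sigma\) for \(0\leq i\leq rS\). Then there is a linear subspace \(U\subset\C^r\) of codimension \(\kappa\geq1\) such that
\[(S+1)^{\iota}\ \#\big((\Sigma+U)/U\big)\leq(C\deg P)^\kappa .\]
Here \(\iota=0\) if \(\lambda\in U\), \(\iota=1\) otherwise, and \(C\) depends only on \(r\).

We take \(S=\lfloor(t-1)/r\rfloor\), so that \(S+1\geq t/r\), and \(\Sigma=\{j\in T\Z^r:\|j\|\leq\gamma n/(2r)\}\). This is a grid with \(m\gg n\) points on each side. Let \(\kappa'\) be the dimension over \(\Q\) of the image of \(\Q^r\) in \(\C^r/U\). Then \(\kappa'\geq\kappa\), and \((\Sigma+U)/U\) has at least \(m^{\kappa'}\) elements. If \(\lambda\notin U\), we obtain \(C\deg P\geq(S+1)^{1/r}m\), as required. If \(\lambda\in U\), then \(U\) is not defined over \(\Q\), because the coordinates of \(\lambda\) are linearly independent over \(\Q\). In this case \(\kappa'\geq\kappa+1\) and \(C\deg P\geq m^{1+1/r}\), which is sufficient for large \(n\).
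\end{proof}

The next lemma is an analogue of Shidlovsky's lemma, with translations in place of derivatives. It is essential that the bound is uniform in \(y\).

\begin{lemma}\label{ZERO}
Let \(B=1\). There is a constant \(c_2>0\) such that
\[\rk M(y)\geq c_2\,s^{1/r}n^r\qquad\text{for all } y\in\C^s \text{ with } y_0\neq0 .\]
\end{lemma}
\begin{proof}
We may assume that \(y_0=1\), and we write \(\Psi=\Psi_1\) and \(\Phi_j(z)=\Psi_{1,j}(y;z)\). Let \(1\leq m\leq h\), and suppose that the \(mn^r\) columns with \(k<m\) are linearly dependent. It suffices to show that this implies \(m\gg s^{1/r}\).

A dependence is given by polynomials \(P_0,\ldots,P_{m-1}\in\mathcal P\), not all zero. By Leibniz's rule,
\[\sum_{k<m}\partial^k(W_1P_kF)=\sum_{k<m}A_k\,\partial^kF\]
for all functions \(F\), where the \(A_k\) are polynomials of degree at most \(d^*\), not all zero. The dependence means that
\begin{equation}\label{DEP}
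\sum_{k<m}A_k(j+z\lambda)\,\Phi_j^{(k)}(z)\equiv0\pmod{z^h}\qquad(j\in J).
\end{equation}
We will eliminate the functions \(\Phi_j^{(k)}\) from a few translates of this relation.

Let \(\tau=(T,0,\ldots,0)\). By (\ref{SHIFT}), the functions \(R_\mu(x)=\Psi(x+\mu\tau)-\Psi(x)\), \(\mu\geq0\), are rational. By (\ref{SHIFT}) and (\ref{LOC}), the difference \(\Phi_j(z)-\Psi(j+z\lambda)\) does not depend on \(j\). Hence
\begin{equation}\label{DIFF}
\Phi_{j+\mu\tau}(z)=\Phi_j(z)+R_\mu(j+z\lambda)\qquad\text{if } j,\ j+\mu\tau\in J.
\end{equation}
For \(\mu\geq0\) we define
\[G_\mu(x)=\sum_{k<m}A_k(x+\mu\tau)\,\partial^kR_\mu(x),\qquad
v_\mu=\big(G_\mu(x),A_0(x+\mu\tau),\ldots,A_{m-1}(x+\mu\tau)\big).\]
Since \(R_{\mu+1}(x)=R_\mu(x+\tau)+R_1(x)\), we have \(v_{\mu+1}=\mathcal Sv_\mu\), where \(\mathcal S\) is the map on \(\C(x)^{m+1}\) given by
\[\mathcal S(G,E_0,\ldots,E_{m-1})=\Big(G(x+\tau)+\sum_{k<m}E_k(x+\tau)\,\partial^kR_1(x),\ E_0(x+\tau),\ldots,E_{m-1}(x+\tau)\Big).\]
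This map is additive and satisfies \(\mathcal S(gv)=g(x+\tau)\mathcal Sv\) for \(g\in\C(x)\). Let \(w\leq m\) be the largest index such that \(v_0,\ldots,v_w\) are linearly independent over \(\C(x)\). Their span \(\mathcal E\) is stable under \(\mathcal S\), so it contains all \(v_\mu\).

We claim that \(\mathcal E\) contains \((1,0,\ldots,0)\). As \(\deg A_k\leq d^*\), the vector \((\mathcal S-1)^{d^*+1}v_0\) has the form \((G,0,\ldots,0)\), and we have to show that \(G\neq0\). Put \(F=\sum_kA_k\partial^k\Psi\). Then
\[F(x+\mu\tau)=G_\mu(x)+\sum_{k<m}A_k(x+\mu\tau)\,\partial^k\Psi(x),\]
so \(G\) is the difference of order \(d^*+1\) of \(F\) with step \(\tau\). Let \(k\) be the largest index with \(A_k\neq0\). Fix \(x'\in\C^{r-1}\) such that \(A_k(\cdot,x')\neq0\) and such that \(\ell_\nu(0,x')\notin\Z\) for \(\nu\neq0,q/2\). Then only the terms \(\nu=0\) and \(\nu=q/2\) of \(\Psi\) contribute to the poles of \(F(\cdot,x')\) at the integers. For \(t\in\Z\), let \(c(t)\) be the coefficient of \((x_1-t)^{-k-1}\) in the Laurent expansion of \(F(x_1,x')\) at \(t\). We find
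\[c(t)=(-1)^{k+1}k!\,A_k(t,x')\cdot\begin{cases}f(t)&\text{if } t>n,\\ (-1)^af(-t)&\text{if } t<-n.\end{cases}\]
If \(G=0\), then the difference of order \(d^*+1\) of \(c\) with step \(T\) vanishes, so \(c\) is a polynomial on each residue class modulo \(T\). Comparing the two ranges of \(t\), we obtain \(f(t)=(-1)^af(-t)\) for all \(t\). This contradicts (\ref{PAR}), and the claim is proved.

By the claim, the \(w+1\) vectors obtained from \(v_0,\ldots,v_w\) by deleting the first component have rank \(w\). By Cramer's rule there are polynomials \(\Gamma_0,\ldots,\Gamma_w\) of degree at most \(md^*\), not all zero, such that
\begin{equation}\label{CRAM}
\sum_{\mu=0}^w\Gamma_\mu(x)A_k(x+\mu\tau)=0\qquad(0\leq k<m).
\end{equation}
The rational function \(G^*=\sum_\mu\Gamma_\mu G_\mu\) is not zero, since \(v_0,\ldots,v_w\) are independent. Let \(j\in J'\). As \(n\) is large, we have \(j+\mu\tau\in J\) for \(\mu\leq m\). So (\ref{DEP}) at \(j+\mu\tau\) and (\ref{DIFF}) give
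\[G_\mu(j+z\lambda)+\sum_{k<m}A_k(j+\mu\tau+z\lambda)\,\Phi_j^{(k)}(z)\equiv0\pmod{z^h}.\]
We multiply by \(\Gamma_\mu(j+z\lambda)\) and sum over \(\mu\). In view of (\ref{CRAM}), this yields
\[G^*(j+z\lambda)\equiv0\pmod{z^h}\qquad(j\in J').\]
Each \(R_\mu\) is a linear combination of \(O(\mu)\) fractions \(1/(t-\ell_\nu(x))\). So the functions \(\partial^kR_\mu\) with \(k,\mu\leq m\) can be written with a common denominator, and with numerators, whose degrees are bounded in terms of \(s\). Multiplying \(G^*\) by this denominator, we obtain a nonzero polynomial of degree \(O(mn)\) to which Lemma \ref{POLY} applies with \(t=h\). Hence \(m\gg s^{1/r}\).
\end{proof}

Our last auxiliary result is needed only for Theorem \ref{MAIN2}. By the \emph{order} of a nonzero vector \(y\in\C^s\) we mean the least index \(k\) with \(y_k\neq0\). We fix an integer \(C_2>\max(q,(r/c_1)^r)\).

\begin{lemma}\label{TRI}
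Let \(\rho\) be an integer with \(C_2B^r\leq\rho\leq s/8\). If a subspace \(Y\subset\C^s\) contains vectors of at least \(2C_2B^{r+1}\) different orders in the interval \([\rho,s-3\rho)\), then
\[\rk_YM\geq\rho B(Bn)^r .\]
\end{lemma}
\begin{proof}
Put \(t_0=C_2B^r\). Let \(\mathcal P_t\) be the space of all \(P\in\mathcal P\) with \(P(j+z\lambda)\equiv0\pmod{z^t}\) for every \(j\in J\). The elements of \(\mathcal P\) have degree less than \(rBn\), so \(\mathcal P_{t_0}=\{0\}\) by Lemma \ref{POLY}. Choosing a complement \(\mathcal G_t\) of \(\mathcal P_{t+1}\) in \(\mathcal P_t\), we obtain \(\mathcal P=\bigoplus_{t<t_0}\mathcal G_t\). For \(P\in\mathcal G_t\), let \(P^*(j)\) be the coefficient of \(z^t\) in \(P(j+z\lambda)\). If \(P^*(j)=0\) for all \(j\in J\), then \(P=0\). Moreover, each of the \(q\) factors of \(W_b(j+z\lambda)\) has a simple zero at \(z=0\). So this polynomial begins with a term \(W_b^*(j)z^q\), where \(W_b^*(j)\neq0\).

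Among the given orders we can find a set \(O\) of \(Bt_0\) elements such that either \(o+q<h\) for all \(o\in O\), or \(o+q\geq h\) for all \(o\in O\). Let \(\Omega\) be the set of integers in \([0,\rho)\) in the first case, and in \([h-2\rho,h-\rho)\) in the second case. Since \(q<t_0\leq\rho\leq s/8\), \(s\leq2h+1\) and \(\rho\leq o<s-3\rho\), we have in both cases
\begin{equation}\label{RANGE}
0\leq w+t<h,\qquad 0\leq o+q-w<h\qquad(w\in\Omega,\ 0\leq t<t_0,\ o\in O).
\end{equation}
We consider the vectors \((P_{b,k})\) of the form
\[P_{b,k}=\sum_{\substack{w\in\Omega,\ 0\leq t<t_0\\ w+t=k}}P_{b,w,t},\qquad P_{b,w,t}\in\mathcal G_t .\]
By (\ref{RANGE}) they form a space of dimension \(\rho B(Bn)^r\). It suffices to show that no nonzero vector of this space is annihilated by all \(M(y)\), \(y\in Y\).

Suppose that there is such a vector, and let \(w\) be the largest index for which some \(P_{b,w,t}\) is not zero. Let \(y\in Y\) have order \(o\in O\). Then \(y_0=0\), and \(\Psi_{b,j}(y;z)\) begins with \(y_ob^oz^o\). We look at the row \((j,i)\) with \(i=o+q-w\), which exists by (\ref{RANGE}). The contribution of \(P_{b,w',t}\) to this row is a derivative of order \(o+q+t-(w-w')\) of a function which vanishes to order at least \(o+q+t\). It is zero for \(w'<w\). Dividing the remaining terms by \(\Delta^{q+r+1}y_o\,(o+q)!\), we obtain
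\[\sum_{b=1}^Bb^o\sum_{t=0}^{t_0-1}W_b^*(j)\,P_{b,w,t}^*(j)\,(o+q+1)(o+q+2)\cdots(o+q+t)=0\qquad(o\in O,\ j\in J).\]
For fixed \(j\), the left-hand side has the form \(\sum_bp_b(o)b^o\) with polynomials \(p_b\) of degree less than \(t_0\). By Rolle's theorem, applied to the real and imaginary parts, such a function has fewer than \(Bt_0\) real zeros unless all \(p_b\) vanish. Hence \(P^*_{b,w,t}(j)=0\) for all \(b\), \(t\) and \(j\). So all \(P_{b,w,t}\) are zero, which contradicts the choice of \(w\).
\end{proof}

\section{Main Results}

In Theorems \ref{MAIN1} and \ref{MAIN2}, \(q\geq2\) is an even integer, \(r=\varphi(q)\), \(a\) is an integer, and \(f:\Z\to\overline\Q\) is a periodic function such that \(f(t)\neq(-1)^af(-t)\) for some \(t\). For an arbitrary number field \(K\) and \(s\geq1\) we put
\[N(s)=\dim_K\Span_K\big(\{1\}\cup\{L(k,f):2\leq k\leq s,\ k\equiv a\bmod q\}\big).\]
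Our first main result shows that \(N(s)\) grows at least like a power of \(s\).

\begin{theorem}\label{MAIN1}
There is a constant \(c>0\), depending only on \(q\), \(f\) and \(K\), such that
\[N(s)\geq c\,\frac{s^{1/(2r)}}{\sqrt{\log s}}\]
for all sufficiently large \(s\).
\end{theorem}
\begin{proof}
Enlarging \(K\) cannot increase \(N(s)\), and multiplying \(f\) by a positive integer does not change it. So we may assume that we are in the situation of Section 3. By (\ref{XI}), \(N(s)\) is the dimension over \(K\) of the span of \(\xi_0,\ldots,\xi_{s-1}\). We fix a large \(s\), take an integer \(Q\) which is sufficiently large in terms of \(s\), and let \(g_l\) and \(Y_l\) be as in Theorem \ref{CRIT}.

Suppose that \(g_l\geq Q/\Theta\) for some \(l\) and some \(\Theta\) with \(1\leq\Theta\leq Ds^2\), and let \(1\leq B\leq s\). We choose \(n\) to be the largest multiple of \(T\) with
\[6C_1Bn\log s\leq Q/\Theta .\]
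As \(Q\) is large, \(n\) is as large as required in Section 3, and
\[Bn\leq Q\leq12C_1\Theta Bn\log s .\]
By Lemma \ref{ANAL} and Theorem \ref{CRIT}, the matrix \(M\) with the parameters \(s\), \(B\), \(n\) satisfies
\begin{equation}\label{KEY}
\rk_{Y_l}M\leq2\Theta\,C_1Q(Bn)^{r-1}\leq C_3\,\Theta^2(Bn)^r\log s,
\end{equation}
where \(C_3=24C_1^2\). The space \(Y_l\) contains the vector \(y^{(1)}\), and \(y^{(1)}_0\neq0\). Taking \(B=1\) and comparing (\ref{KEY}) with Lemma \ref{ZERO}, we obtain
\begin{equation}\label{THETA}
c_2\,s^{1/r}\leq C_3\,\Theta^2\log s .
\end{equation}
By (\ref{SUM}) we have \(g_1\geq Q/(DN(s))\). So we may take \(l=1\) and \(\Theta=DN(s)\), and the theorem follows from (\ref{THETA}).
\end{proof}

This proof uses only the first of the vectors provided by Theorem \ref{CRIT}. Using more of them, together with the dilations, we obtain an exponent greater than \(1/2\) for every modulus.

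\begin{theorem}\label{MAIN2}
Let \(\alpha=\frac{r+1}{2r+1}\). There is a constant \(c>0\) such that
\[N(s)\geq c\left(\frac{s}{\log^3s}\right)^{\alpha}\]
for infinitely many \(s\).
\end{theorem}
\begin{proof}
We keep the setting of the preceding proof and suppose, on the contrary, that
\begin{equation}\label{SMALL}
N(t)=o\big((t/\log^3t)^\alpha\big),\qquad\text{as } t\to\infty .
\end{equation}
Then the positive sequence \(N(t)/t\) tends to zero. So there are infinitely many \(s\) such that
\begin{equation}\label{RECORD}
\frac{N(t)}t\geq\frac{N(s)}s\qquad(1\leq t\leq s).
\end{equation}
In what follows, \(s\) tends to infinity through these values, and for each \(s\) we fix a sufficiently large \(Q\).

Since \(\sum_{l\leq s}1/l\leq\log(es)\), it follows from (\ref{SUM}) that there is an index \(l\leq N(s)\) with
\[g_l\geq Q/\Theta,\qquad\text{where }\Theta=Dl\log(es).\]
By (\ref{THETA}) we have \(l\geq s^{1/(3r)}\) for large \(s\). Observing that \(1/\alpha=2-\frac1{r+1}\), we put
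\[B=\left\lfloor\Big(\frac l{4C_2}\Big)^{1/(r+1)}\right\rfloor,\qquad\rho=\left\lceil C_4\,l^{1/\alpha}\log^3s\right\rceil,\]
where the constant \(C_4\geq1\) is so large that \(\rho B>C_3\Theta^2\log s\). We have \(1\leq B\leq s\) and \(\rho\geq l\geq C_2B^r\). Moreover, \(\rho=o(s)\) by (\ref{SMALL}). Now (\ref{KEY}) shows that \(\rk_{Y_l}M<\rho B(Bn)^r\). By Lemma \ref{TRI}, the vectors in \(Y_l\) have fewer than \(2C_2B^{r+1}\leq l/2\) different orders in \([\rho,s-3\rho)\).

As \(Y_l\) has dimension \(l\), its nonzero vectors have exactly \(l\) different orders. If \(\xi_k\) is a \(K\)-linear combination of \(\xi_0,\ldots,\xi_{k-1}\), then the same relation holds on \(X\supset Y_l\), and \(k\) is not one of these orders. Hence at most \(N(\rho)\) of them lie in \([0,\rho)\), and at most \(N(s)-N(s-3\rho)\) lie in \([s-3\rho,s)\). Using (\ref{RECORD}), we arrive at
\begin{equation}\label{LAST}
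\frac l2\leq N(\rho)+N(s)-N(s-3\rho)\leq N(\rho)+\frac{3\rho N(s)}s .
\end{equation}
Since \(\log\rho\geq\log l\gg\log s\), the assumption (\ref{SMALL}) gives \(N(\rho)=o(l)\). Since \(l\leq N(s)\), it also gives
\[\frac{\rho N(s)}s\ll l\cdot\frac{N(s)^{1/\alpha}\log^3s}s=o(l).\]
This contradicts (\ref{LAST}).
\end{proof}

Finally, we return to the Riemann zeta function and to Dirichlet \(L\)-functions. Here no condition on the progression remains.

\begin{theorem}\label{MAIN3}
Let \(a\) and \(q\geq1\) be integers.
\begin{itemize}
\item[(i)] The numbers \(\zeta(k)\) with \(k\geq2\) and \(k\equiv a\bmod q\) span a space of infinite dimension over \(\Q\). In particular, infinitely many of them are irrational. If \(q\) is even and \(a\) is odd, the bounds (\ref{I1}) and (\ref{I2}) hold.
\item[(ii)] For every Dirichlet character \(\chi\) and every number field \(K\), the numbers \(L(k,\chi)\) with \(k\geq2\) and \(k\equiv a\bmod q\) span a space of infinite dimension over \(K\).
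\end{itemize}
\end{theorem}
\begin{proof}
We begin with (ii). Replacing \(q\) with \(2q\), we may assume that \(q\) is even. If \(\chi(-1)\neq(-1)^a\), then (\ref{PAR}) holds for \(f=\chi\) and \(t=1\), and Theorem \ref{MAIN1} applies. If \(\chi(-1)=(-1)^a\), it is classical that each \(L(k,\chi)\) with \(k\geq 2\) in the progression is a nonzero algebraic multiple of \(\pi^k\). In this case the statement follows from the transcendence of \(\pi\).

The first statement of (i) is the case \(\chi=1\), \(K=\Q\). The bounds (\ref{I1}) and (\ref{I2}) are Theorems \ref{MAIN1} and \ref{MAIN2} for \(f=1\).
\end{proof}

\begin{remark}
Let \(1\leq u\leq T\), and let \(f\) be the characteristic function of the class \(u\bmod T\). Then \(L(k,f)=T^{-k}\zeta(k,u/T)\), where \(\zeta(k,\cdot)\) is the Hurwitz zeta function. Condition (\ref{PAR}) holds unless \(a\) is even and \(u/T\in\{\frac12,1\}\), and in that case the values are nonzero rational multiples of \(\pi^k\). So, for every rational parameter in \((0,1]\), the values of the Hurwitz zeta function along any arithmetic progression of integers \(k\geq2\) also span a space of infinite dimension over \(\Q\).
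\end{remark}

\end{document}
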